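\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}

\begin{document}
\begin{titlepage}
\begin{center}
{\Large Maximal growth of eigenfunctions without poles\\[4pt] and without topological restrictions}
\vskip 0.7cm
Claude. Autonomous unpublished manuscript
\end{center}
\vskip .9cm

\begin{abstract}
We show that the bound $\|\Psi\|_\infty\le C\lambda^{(n-1)/2}$ for Laplace eigenfunctions is attained on explicit real analytic $n$-spheres, $n\ge3$, on which the closed geodesics through any point form a set of measure zero. Thus the theorem of Sogge and Zelditch, that an analytic surface attaining the bound has a pole, fails in every higher dimension. We also show that every closed manifold of dimension $n\geq2$ carries a smooth metric whose eigenfunctions attain this bound and all of Sogge's $L^p$ bounds. None of the topological restrictions known for analytic metrics therefore survives for smooth ones.
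\end{abstract}
\end{titlepage}

\section{Introduction}

In a series of articles \cite{SZ02,SZ16a,SZ16b} Sogge and Zelditch studied the size of the solutions of
\begin{equation}
\Delta_g\Psi+\lambda^2\Psi=0,\qquad \|\Psi\|_{2}=1,
\end{equation}
on a closed connected Riemannian manifold $(M,g)$ of dimension $n\ge2$. For $\lambda\geq 1$ and $2\le p\le\infty$ one has \cite{Hor,Sog}
\begin{equation}\label{Lp}
\|\Psi\|_p\le C\lambda^{\sigma(p)},\qquad
\sigma(p)=\max\Big\{\frac{n-1}{2}\Big(\frac12-\frac1p\Big),\ \frac{n-1}{2}-\frac np\Big\}.
\end{equation}
The metric has \emph{maximal growth} if $\|\Psi\|_\infty\ge c\lambda^{(n-1)/2}$, with $c>0$, along a sequence of eigenfunctions with $\lambda\to\infty$. The round sphere is the model, and the problem is to find out how much of its geometry is really needed.

A point is \emph{self-focal} if all unit speed geodesics leaving it come back at a common time. It is a \emph{pole} if they come back with their initial velocities. Maximal growth requires a point at which the looping directions have positive measure \cite{SZ02}. Finer necessary conditions were found in \cite{STZ,Gal,CG}.

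For real analytic metrics much more is true. There must be a self-focal point \cite{SZ02}. By the theorem of B\'erard-Bergery \cite[Theorem 7.37]{Besse}, $\pi_1(M)$ is then finite and $H^*(M;\Q)$ is generated by one element. The first return map of some self-focal point must preserve an absolutely continuous measure \cite{SZ16a}. On an analytic \emph{surface} there must be a pole \cite{SZ16b}.

These theorems leave two questions. Is a pole necessary for analytic metrics when $n\ge3$? Does maximal growth restrict the topology when the metric is only smooth? The closest earlier examples we know go in the negative direction and decide neither question. Ellipsoids of dimension at least three with four or more distinct axes have no self-focal point \cite{GZ}. A torus of revolution containing a round band has many loops but need not have maximal growth \cite{SZ02}. The difficulty in the second case is that quasimodes need not be close to eigenfunctions \cite{Arn}.

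In this article both questions are answered in the negative.

\medskip
\noindent\textbf{A.} \emph{For every $n\ge3$ there are real analytic metrics on $S^n$, arbitrarily close to the round one, that have maximal growth although at every point the directions of closed geodesics have measure zero. In particular they have no pole.}

\medskip
\noindent\textbf{B.} \emph{Every closed connected manifold of dimension $n\ge2$ carries a smooth metric with maximal growth. It can be chosen so that for every $2\le p\le\infty$ a sequence of eigenfunctions with $\lambda\to\infty$ satisfies $\|\Psi\|_p\ge c\lambda^{\sigma(p)}$.}

\medskip
The first construction resembles the mechanism used by Tremblay, Turbiner and Winternitz \cite{TTW} for a family of potentials in the plane. There the radial motion has a period that does not depend on the angular parameter, and the orbits close when this parameter is rational. For A the radial period is likewise fixed, but the angular advance varies from one orbit to another. The refocusing survives, while almost all orbits fail to close. For B we use the degeneracy of spherical harmonics, similar to that recalled in \cite{TTW}: the energy depends on a single combination of the quantum numbers. A concentrated state can then be attached to a less concentrated one of exactly the same energy, and only the latter has to be continued over the manifold.

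Several ingredients are borrowed. Deformations of the form (\ref{metric}) were used by Gordon \cite{Gor} and Schueth \cite{Sch} to construct isospectral metrics. The insertion of a round band comes from \cite{SZ02}. Absorbing an error term into the coefficients of an elliptic equation goes back to Pli\'s \cite{Plis}, and metrics were fitted to eigenfunctions in \cite{BLS}. Section 4.3 is a constrained version of the splitting argument of Uhlenbeck \cite{Uhl}.

In Section 2 we integrate the relevant geodesics of a twisted sphere and obtain A. Section 3 provides the separated solutions in a round tube. In Section 4 they are turned into exact eigenfunctions on an arbitrary manifold, which gives B. The lowest dimensions are written out in Section 5.

\section{Integration of the geodesic equations on a twisted sphere}

\subsection{The basic equations}

Put $d=n-1$ and write
\[
S^n=\{(z,y)\in\mathbb C\times\R^d:\ |z|^2+|y|^2=1\}.
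\]
Let $g_0$ be the round metric and $K=\pa_\varphi$ the generator of the rotations $z\mapsto e^{i\varphi}z$. In this section $d\ge2$.

Let $J$ act as the standard complex structure on the first $2\lfloor d/2\rfloor$ coordinates of $y$, with $Je_1=e_2$, and let $Je_d=0$ if $d$ is odd. We introduce the one-form
\begin{equation}\label{beta}
\beta=\ep\big(\langle Jy,dy\rangle+\delta\,y_d^3\,dy_1\big),\qquad
\delta=\begin{cases}0&d\text{ even},\\ 1&d\text{ odd},\end{cases}
\end{equation}
and the metric
\begin{equation}\label{metric}
g_\ep(v,v)=|v+\beta(v)K|_0^2 .
\end{equation}
Since $\beta(K)=0$, the map $v\mapsto v+\beta(v)K$ is unipotent. Hence $g_\ep$ is a real analytic Riemannian metric with the same volume form as $g_0$. It tends to $g_0$ as $\ep\to0$. Its Hamiltonian is
\begin{equation}\label{H}
H=\tfrac12|p-p_\varphi\beta|_0^2,\qquad p_\varphi=p(K),
\end{equation}
and $p_\varphi$ is an integral of motion. From now on we assume
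\begin{equation}\label{irr}
\sqrt{1+\ep^2}\notin\Q .
\end{equation}

\subsection{The invariant eigenfunctions}

Let $Kf=0$. For every smooth function $\psi$ we have from (\ref{H})
\[
\int\langle df,d\psi\rangle_{g_\ep}=\int\langle df,d\psi\rangle_0-\int\langle df,\beta\rangle_0\,K\psi .
\]
The last integral vanishes because $\langle df,\beta\rangle_0$ and the volume form are invariant under $K$. Thus $\Delta_{g_\ep}f=\Delta_{g_0}f$.

A zonal spherical harmonic centered at a point with $z=0$ depends only on $y$. It is therefore an eigenfunction of $g_\ep$, with unchanged eigenvalue and unchanged norms. Let $D_k\asymp k^{n-1}$ be the dimension of the space of spherical harmonics of degree $k$. For every $k$ we obtain a normalized eigenfunction with
\begin{equation}\label{zonal}
\lambda^2=E_k=k(k+n-1),\qquad \|\Psi\|_\infty^2=\frac{D_k}{\vol S^n}.
\end{equation}
So $g_\ep$ has maximal growth.

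\subsection{The trajectories with $p_\varphi=0$}

On the set $p_\varphi=0$ the Hamiltonian vector field of (\ref{H}) is that of the round sphere, minus $\langle p,\beta\rangle_0$ times the generator of the rotations. The two flows commute and $\langle p,\beta\rangle_0$ is invariant under rotations. Each trajectory is therefore a round one, rotated at time $t$ through the angle $-\int_0^t\beta(\dot y)\,dt$. In particular
\begin{equation}\label{yt}
y(t)=y\cos t+\xi\sin t
\end{equation}
for every $\ep$. After time $2\pi$ the initial point of phase space has been rotated through $-\Theta$, where
\begin{equation}\label{Theta}
\Theta=\oint\beta=\pi\ep\Big(2\langle Jy,\xi\rangle+\frac{3\delta}{4}(y_d^2+\xi_d^2)(y_d\xi_1-y_1\xi_d)\Big).
\end{equation}
For $y\ne0$ the least period of (\ref{yt}) is $2\pi$. A trajectory with $y\neq0$ and $z(t)\not\equiv0$ is thus closed if and only if $\Theta\in2\pi\Q$.

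Fix a point $(z,y)$ with $y\ne0$. We claim that $\Theta$ does not vanish for all unit covectors with $p_\varphi=0$ at this point. These covectors include those whose round velocity is $(0,\xi)$, for any unit vector $\xi\in y^\perp$. For even $d$ it suffices to take $\xi=Jy/|y|$. For odd $d$ we write $\Theta=\pi\ep(A_1+A_3)$, where
\[
A_1=2\langle Jy,\xi\rangle+\tfrac34y_d^2\,\ell,\qquad A_3=\tfrac34\xi_d^2\,\ell,\qquad \ell=y_d\xi_1-y_1\xi_d .
\]
Suppose that $A_1+A_3$ vanishes on the unit sphere of $y^\perp$. Then $A_3=-|\xi|^2A_1$ on $y^\perp$. Now $A_3$ is a product of real linear forms, whereas $|\xi|^2$ is irreducible over $\R$, because $\dim y^\perp\ge2$. Hence $A_1$ and $A_3$ both vanish on $y^\perp$, and so does one of $\xi_d$ and $\ell$.

In the first case $y$ is parallel to $e_d$, and $A_1(e_1)=\frac34y_d^3\ne0$. In the second case the vector $y_de_1-y_1e_d$, which lies in $y^\perp$, is zero. Then $A_1(Jy)=2|y|^2\ne0$. Both cases are contradictory and the claim follows.

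The unit covectors with $p_\varphi=0$ form a sphere of dimension at least one, on which $\Theta$ is continuous, odd and not identically zero. Those with $z(t)\equiv0$ occur only if $z=0$, and they then form a subsphere of codimension two. The remaining ones form a connected dense set, on which $\Theta$ takes a whole interval of values. Hence \emph{a non-closed geodesic passes through every point with $y\ne0$.}

\subsection{The circle $y=0$ and the absence of poles}

For $z\ne0$ we use the coordinates $(\varphi,y)$, in which
\[
2H=\frac{p_\varphi^2}{1-|y|^2}+|p_y-p_\varphi\beta|^2-\langle y,p_y-p_\varphi\beta\rangle^2 .
\]
The circle $y=p_y=0$, $p_\varphi=1$ is a closed geodesic of length $2\pi$. The transverse motion linearized along it has Hamiltonian $\frac12(|y|^2+|p_y-\ep Jy|^2)$. For $\zeta=y_1+iy_2$ this gives
\begin{equation}\label{jac}
\ddot\zeta+2i\ep\dot\zeta+\zeta=0,\qquad \zeta(t)=e^{-i\ep t}\sin\big(\sqrt{1+\ep^2}\,t\big),
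\end{equation}
where the solution shown vanishes at $t=0$. If a point of the circle were a pole, the common period would be a multiple of $2\pi$ and also a zero of (\ref{jac}). This contradicts (\ref{irr}). Together with Section 2.3, this shows that $g_\ep$ has no pole.

It remains to see that a point at which the closed directions have positive measure is a pole. Let $\Phi_t$ be the geodesic flow and $\Sigma$ the unit sphere at the point. Suppose that $\Phi_{t_0}v_0=v_0\in\Sigma$ with $t_0>0$. Take an analytic hypersurface through the point, transverse to $v_0$. The time at which the geodesic with direction $v$ crosses it near $t_0$ is an analytic function $\tau(v)$ on a connected neighborhood of $v_0$. All solutions of $\Phi_tv=v$ near $(v_0,t_0)$ lie on its graph.

Countably many such graphs contain all the solutions. On one of them the analytic equation $\Phi_{\tau(v)}v=v$ holds on a set of positive measure, and hence identically. By the first variation formula $\tau$ is a constant $l$. By analyticity $\Phi_lv=v$ on all of $\Sigma$, so the point is a pole.

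Thus for $g_\ep$ the closed directions have measure zero at every point. In view of (\ref{zonal}), statement A is proved.

\section{The separated solutions in a round tube}

From here on $n\ge2$. We put $z=\cos\rho\,e^{i\varphi}$ and $y=\sin\rho\,\omega$, with $0\le\rho\le\pi/2$ and $\omega\in S^{n-2}$. Then
\[
g_0=d\rho^2+\cos^2\!\rho\,d\varphi^2+\sin^2\!\rho\,d\omega^2 .
\]
The tube $T_b=\{\rho<b\}$ is diffeomorphic to $S^1\times B^{n-1}$; for $n=2$ it is a band. We fix $0<a<b_0<\pi/2$ and set
\begin{equation}\label{const}
\eta=\frac{\sin^2a}{11},\qquad \alpha=\frac{\eta\cos b_0}{3}.
\end{equation}

The degree $k$ will be large, $E=E_k$, and $c,C$ denote positive constants independent of $k$. A function or tensor depending on $k$ is called \emph{negligible} if it and each of its derivatives are $O(k^{-L})$ for every $L$. Multiplication by a factor whose derivatives are each polynomially bounded preserves this property.

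\subsection{The concentrated states}

Let $o$ be the point $z=1$, $y=0$, and let $e$ be the unit vector $z=i$, $y=0$. For a unit vector $\theta\in o^\perp$ the function
\[
G_\theta(x)=\big(\langle x,o\rangle+i\langle x,\theta\rangle\big)^k,\qquad x\in S^n,
\]
is a spherical harmonic of degree $k$. We have $|G_\theta|\le1$, $|\nabla G_\theta|\le2k$ and $G_\theta(o)=1$. We use two real spherical harmonics:
\begin{equation}\label{u}
u^{(1)}=\operatorname{Re}\big(\text{mean of $G_\theta$ over }|\theta-e|\le\alpha\big),\qquad
u^{(2)}=\operatorname{Re}G_e=\cos^k\!\rho\,\cos k\varphi .
\end{equation}

On harmonics of degree $k$ the $L^2$ product is a positive multiple of the Fischer product $\overline{Q}(\pa)P$ of polynomials. Hence
\[
\int G_\theta\overline{G_{\theta'}}=c_k\,(1+\langle\theta,\theta'\rangle)^k\ge0 .
\]
It follows that $\|u^{(1)}\|_2\le C\|Z\|_2$, where $Z$ is the mean of $G_\theta$ over all $\theta$. This is the zonal harmonic with $Z(o)=1$, so that $\|Z\|_2^2=\vol S^n/D_k$. Using also the gradient bound, we obtain
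\begin{equation}\label{u1}
\|u^{(1)}\|_2\le Ck^{-\frac{n-1}{2}},\qquad u^{(1)}\ge\tfrac12\ \text{ within distance $\tfrac1{4k}$ of $o$}.
\end{equation}
For the second function, considering $\rho\le k^{-1/2}$ gives directly
\begin{equation}\label{u2}
\|u^{(2)}\|_2\le Ck^{-\frac{n-1}{4}},\qquad \vol\{x\in T_a:\ u^{(2)}\ge\tfrac14\}\ge ck^{-\frac{n-1}{2}}.
\end{equation}

Let $u$ stand for either function. For $|\theta-e|\le\alpha$ we have $|\langle x,o\rangle+i\langle x,\theta\rangle|\le\cos\rho+\alpha$. By (\ref{const}), for $\rho\le b_0$ and every $l$,
\begin{equation}\label{udecay}
|\nabla^lu|\le C_lk^l(\cos\rho+\alpha)^k\le C_lk^le^{\eta k/3}\cos^k\!\rho .
\end{equation}

\subsection{The carrier state}

The spherical harmonics that do not depend on $\omega$ are spanned by the functions $\cos^m\!\rho\,P_j(\sin^2\rho)\,e^{\pm im\varphi}$. Here $P_j(s)$ is the monic Jacobi polynomial of degree $j$ for the weight $s^{(n-3)/2}(1-s)^m$ on $[0,1]$. The energy depends only on $m+2j$, which is the degree. We take
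\[
j=\lfloor\eta k\rfloor,\qquad m=k-2j,
\]
and put
\begin{equation}\label{Y}
Y=R(\rho)\cos m\varphi,\qquad R=e^{-\eta k/3}(2\eta)^{-j}\cos^m\!\rho\;P_j(\sin^2\rho).
\end{equation}
Thus $Y$ has the same eigenvalue $E$ as $u$. The radial equation is
\begin{equation}\label{radial}
(WR')'=W\Big(\frac{m^2}{\cos^2\rho}-E\Big)R,\qquad W=\cos\rho\,\sin^{n-2}\!\rho .
\end{equation}

Among monic polynomials of degree $j$, $P_j$ has the least weighted norm. We compare it with $s^j$ and use
\[
\max_{0\le s\le1}(1-s)^ms^{2j}\le(2j/k)^{2j}\le(2\eta)^{2j}.
\]
This gives $\|Y\|_2\le Ce^{-\eta k/3}$, and by (\ref{Lp})
\begin{equation}\label{Ysmall}
\sup_{S^n}|Y|\le Ce^{-ck}.
\end{equation}

All $j$ zeros $s_i$ of $P_j$ lie in $(0,1)$. None corresponds to a value $\rho_0$ with $m^2>E\cos^2\rho_0$. Indeed, multiplying (\ref{radial}) by $R$ and integrating from such a zero to $\pi/2$ would give
\[
\int_{\rho_0}^{\pi/2} W\Big(R'^2+\Big(\frac{m^2}{\cos^2\rho}-E\Big)R^2\Big)d\rho=0,
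\]
which is impossible. Hence $s_i\le1-m^2/E\le5\eta$ for large $k$. For $\rho\ge a$ we then have $\sin^2\rho-s_i\ge6\eta$, so that
\begin{equation}\label{Rlow}
R\ge e^{-\eta k/3}\,3^j\cos^k\!\rho\ge\tfrac13e^{2\eta k/3}\cos^k\!\rho .
\end{equation}

The logarithmic derivative of $R$ is given by
\[
q=-\frac{R'}{R}=\sin\rho\cos\rho\Big(\frac{m}{\cos^2\rho}-\sum_{i=1}^j\frac{2}{\sin^2\rho-s_i}\Big).
\]
For $\rho\geq a$ the sum is at most $k/3$, while $m\ge9k/11$. Therefore
\begin{equation}\label{q}
ck\le q\le Ck\qquad(a\le\rho\le b_0),
\end{equation}
and each derivative of $q$ is $O(k)$ there. Comparing (\ref{udecay}) with (\ref{Rlow}) we find that
\begin{equation}\label{uR}
u/R\ \text{ is negligible on }a\le\rho\le b_0 .
\end{equation}
So $Y$ is exponentially small everywhere, and yet its amplitude dominates $u$ in this layer.

\subsection{A small change of the energy}

Let $a<b\le b_0$ and $|E'-E|\le e^{-\sqrt k}$. Let $\gamma R$ be the solution on $[a,b]$ of (\ref{radial}), with $E'$ in place of $E$, for which $\gamma(b)=1$ and $\gamma'(b)=0$. Then $(WR^2\gamma')'=(E-E')WR^2\gamma$, that is,
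\[
\gamma'(\rho)=\frac{E'-E}{W(\rho)R(\rho)^2}\int_\rho^bWR^2\gamma\,d\rho .
\]
Since $R$ is positive and decreasing, $|\gamma'|\le Ce^{-\sqrt k}\sup|\gamma|$. Hence $\gamma-1$ and $\gamma'$ are $O(e^{-\sqrt k})$. The higher derivatives are estimated from
\[
\gamma''=(2q-W'/W)\gamma'+(E-E')\gamma .
\]
We conclude that on $a\le\rho\le b$
\begin{equation}\label{gamma}
(\Delta_{g_0}+E')(\gamma Y)=0,\qquad \gamma-1\ \text{ is negligible}.
\end{equation}

\section{Exact eigenfunctions on an arbitrary manifold}

Let $M$ be a closed connected manifold of dimension $n\ge2$. We embed $\overline T_{b_0}$ in a coordinate ball of $M$. Let $\mathcal M$ be the set of smooth metrics on $M$ that equal $g_0$ on $\overline T_a$. It is a nonempty open subset of a closed affine subspace of a Fr\'echet space, and hence a Baire space in the $C^\infty$ topology.

\subsection{Fitting the metric to a given function}

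Let $g$ be a metric and $w$ a real function with $dw\ne0$ on an open set $U$. On $U$ put $N=\nabla w/|\nabla w|$ and $\Pi=I-N\otimes N$. Take the following objects, all with compact support in $U$:
\begin{itemize}
\item a small vector field $X$ and a small function $\nu$;
\item a traceless symmetric endomorphism $S$ with $SN=0$.
\end{itemize}
We define
\begin{equation}\label{B}
V=\frac{N+X/|\nabla w|}{1+\nu},\qquad
B=\frac{V\otimes V}{\langle V,N\rangle}+\mu\,e^{S}\Pi,\qquad
\mu^{n-1}=\frac{1}{(1+\nu)^2\langle V,N\rangle}.
\end{equation}
Then $B$ is symmetric and positive, $BN=V$, and $B=I$ away from the supports. Taking the Schur complement with respect to $N$ gives
\[
\det B=\langle V,N\rangle\mu^{n-1}=(1+\nu)^{-2}.
\]
The metric $g'=g(B^{-1}\cdot,\cdot)$ therefore has volume form $(1+\nu)\,d\!\vol_g$. The $g'$-gradient of $w$ is $(\nabla w+X)/(1+\nu)$. Consequently
\begin{equation}\label{fit}
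(1+\nu)(\Delta_{g'}+E)w=(\Delta_g+E)w+\dv X+E\nu w .
\end{equation}

\subsection{Continuation of the states over $M$}

Let $g\in\mathcal M$ be equal to $g_0$ on a larger tube $T_b$, with $a<b\le b_0$. Choose $a<a_1<a_2<b$ and put $\mathcal A=\{a<\rho<a_1\}$. In the tube we have the exact solution
\[
w_{\rm in}=u+Y,\qquad(\Delta_g+E)w_{\rm in}=0 .
\]

The operator $-\Delta_g$ has at most $Ck^n$ eigenvalues below $E+1$. Hence there is a number $E'$ with
\begin{equation}\label{Eprime}
|E'-E|\le e^{-\sqrt k},\qquad \operatorname{dist}\big(E',\operatorname{spec}(-\Delta_g)\big)\ge ck^{-n}e^{-\sqrt k}.
\end{equation}
Let $\chi_b(\rho)$ be a cutoff function equal to $1$ on $T_{a_2}$ and with compact support in $T_b$. We put
\begin{equation}\label{wout}
v=-(\Delta_g+E')^{-1}\big([\Delta_g,\chi_b]\gamma Y\big),\qquad w_{\rm out}=\chi_b\gamma Y+v .
\end{equation}
By (\ref{gamma}), $(\Delta_g+E')w_{\rm out}=0$ on $M\setminus\overline T_a$.

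The source in (\ref{wout}) is supported in $a_2\le\rho<b$, where $R\le R(a_2)$. By (\ref{Eprime}) and elliptic regularity,
\[
\|v\|_{C^l(M)}\le C_l\,k^{C_l}e^{\sqrt k}R(a_2).
\]
By (\ref{q}) we have $R(a_2)\le e^{-ck}R(\rho)$ on $\mathcal A$. Hence $v/R$ is negligible on $\mathcal A$. By (\ref{Ysmall}), $w_{\rm out}$ is exponentially small on $M\setminus\overline T_a$.

Let $\chi(\rho)$ take values in $[0,1]$, equal $1$ near $\overline T_a$, and have compact support in $T_{a_1}$. We glue both the solutions and the energies:
\begin{equation}\label{glue}
w=\chi\,w_{\rm in}+(1-\chi)\,w_{\rm out},\qquad g_1=\Big(\chi+(1-\chi)\frac{E'}{E}\Big)g .
\end{equation}
The difference $g_1-g$ is negligible. The error
\[
f=(\Delta_{g_1}+E)w
\]
vanishes where $\chi$ is locally equal to $0$ or $1$, so it has compact support in $\mathcal A$. On $\mathcal A$ we have
\[
w-Y=\chi u+(1-\chi)\big((\gamma-1)Y+v\big).
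\]
By (\ref{uR}) and (\ref{gamma}), $(w-Y)/R$ is negligible there, and hence so is $f/R$. Moreover
\[
|\nabla Y|^2=R^2\Big(q^2\cos^2m\varphi+\frac{m^2}{\cos^2\rho}\sin^2m\varphi\Big),\qquad \oint Y^2d\varphi=\pi R^2 .
\]
For large $k$ we therefore have on $\mathcal A$
\begin{equation}\label{nondeg}
|\nabla w|\ge ckR,\qquad \oint w^2d\varphi\ge R^2 .
\end{equation}

We now remove the error by a quadrature along the circles on which $\rho$ and $\omega$ are constant. Put
\begin{equation}\label{quad}
\nu=-\frac{w\oint f\,d\varphi}{E\oint w^2d\varphi},\qquad
F=-\int_0^\varphi(f+E\nu w)\,d\varphi,\qquad X=F\,\pa_\varphi .
\end{equation}
By the choice of $\nu$, the function $F$ is periodic in $\varphi$. Both $\nu$ and $X$ have compact support in $\mathcal A$. The metric $g_1$ is invariant under $\pa_\varphi$ on $\mathcal A$, so its divergence operator gives $\dv X=\pa_\varphi F=-f-E\nu w$.

By (\ref{nondeg}), $\nu$ and $X/|\nabla w|$ are negligible, and the derivatives of $N$ are polynomially bounded. We apply Section 4.1 to $g_1$, with $S=0$. By (\ref{fit}) we obtain a metric $g_2\in\mathcal M$ such that
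\begin{equation}\label{exact}
(\Delta_{g_2}+E)w=0\ \text{ on }M,\qquad g_2-g\ \text{ is negligible}.
\end{equation}
The exact eigenfunction satisfies
\begin{equation}\label{close}
w=u+O(e^{-ck})\ \text{ on }T_a,\qquad w=O(e^{-ck})\ \text{ on }M\setminus T_a .
\end{equation}

\subsection{Removal of the degeneracy}

For $w$ to survive further perturbations, we need the eigenvalue $E$ to be simple. Here $k$ is fixed, and all operations refer to $g_2$. Choose a ball $U\subset\mathcal A$ on which $w\neq0$ and $dw\ne0$.

Suppose that $\psi$ is a real eigenfunction with eigenvalue $E$ that is not a multiple of $w$. By unique continuation \cite{Aro}, $h=\psi/w$ is not constant on $U$. For $X$ and $S$ as in Section 4.1 put $\nu=-\dv X/(Ew)$. Let $B_\tau$ and $g^\tau$ be given by (\ref{B}) with the data $\tau X$, $\tau\nu$, $\tau S$. The family $g^\tau$ is analytic in $\tau$, and by (\ref{fit}) we have $(\Delta_{g^\tau}+E)w=0$ for all small $\tau$.

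Put $\Lambda_\tau=(1+\tau\nu)B_\tau$ and
\[
Q_\tau(\psi)=\int_M\big(|d\psi|^2_{g^\tau}-E\psi^2\big)\,d\!\vol_{g^\tau}.
\]
On $U$ we have the identities
\[
\langle\Lambda_\tau\nabla\psi,\nabla\psi\rangle=w^2\langle\Lambda_\tau\nabla h,\nabla h\rangle+\langle\Lambda_\tau\nabla w,\nabla(h^2w)\rangle,\qquad (\Lambda_\tau-I)\nabla w=\tau X .
\]
Integration by parts gives $\int\langle X,\nabla(h^2w)\rangle=E\int\nu\psi^2$. This cancels the change of the term $-E\psi^2$, and we are left with
\begin{equation}\label{Qdot}
\dot Q(\psi)=\int_Uw^2\langle\dot\Lambda\nabla h,\nabla h\rangle ,
\end{equation}
where the dot denotes the derivative at $\tau=0$. With $\hat X=X/|\nabla w|$, formula (\ref{B}) yields
\begin{equation}
\dot\Lambda=\hat X\otimes N+N\otimes\hat X-\langle\hat X,N\rangle N\otimes N+\frac{(n-2)\nu-\langle\hat X,N\rangle}{n-1}\,\Pi+S .
\end{equation}

We can always make (\ref{Qdot}) positive. Let $\kappa\ge0$ be a suitably placed bump function in $U$.
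\begin{itemize}
\item If $n=2$, then $\dot\Lambda$ is an arbitrary compactly supported traceless symmetric tensor. We take $\kappa$ times the traceless part of $\nabla h\otimes\nabla h$.
\item If $n\ge3$ and $\Pi\nabla h\not\equiv0$, we take $X=0$, and for $S$ we take $\kappa$ times the traceless part, on $N^\perp$, of $\Pi\nabla h\otimes\Pi\nabla h$.
\item If $n\ge3$ and $\Pi\nabla h\equiv0$, we take $S=0$ and $\hat X=\kappa N$. The integrand is then $\kappa w^2|\nabla h|^2$.
\end{itemize}

By analytic perturbation theory \cite[Chapter VII]{Kato}, the derivatives of the eigenvalues issuing from $E$ are the eigenvalues of the form $\dot Q$ on the eigenspace. At least one of them is not zero. For small $\tau\ne0$ the multiplicity of $E$ is therefore smaller, and $w$ is still an eigenfunction.

After finitely many steps we arrive at a metric $g_3\in\mathcal M$, as close to $g_2$ as we wish, for which $E$ is simple and $w$ is its eigenfunction.

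\subsection{Generic metrics containing the tube}

We have $g_3=g_0$ on $T_a$. By (\ref{close}), the $L^2$ norm of $w$ for $g_3$ is at most $\|u\|_{L^2(S^n)}+O(e^{-ck})$. Put $\Psi=w/\|w\|_2$ and $\lambda^2=E$. From (\ref{u1}) and (\ref{u2}) we find a constant $c_0>0$, depending only on $n$, $a$ and $b_0$, with the following property. For all sufficiently large $k$, the choice $u=u^{(1)}$ gives
\begin{equation}\label{prop1}
|\Psi(o)|>c_0\lambda^{\frac{n-1}{2}},\qquad
\vol\big\{x\in T_a:\ |\Psi|>c_0\lambda^{\frac{n-1}{2}}\big\}>c_0\lambda^{-n},
\end{equation}
and the choice $u=u^{(2)}$ gives
\begin{equation}\label{prop2}
\vol\big\{x\in T_a:\ |\Psi|>c_0\lambda^{\frac{n-1}{4}}\big\}>c_0\lambda^{-\frac{n-1}{2}}.
\end{equation}

Let $\mathcal U_l^{(1)}$ be the set of metrics in $\mathcal M$ having a simple eigenvalue $\lambda^2>l$ whose normalized eigenfunction satisfies (\ref{prop1}). Define $\mathcal U_l^{(2)}$ in the same way by (\ref{prop2}). A simple eigenvalue and its eigenfunction depend continuously on the metric, the latter in the uniform norm. All the inequalities are strict, so these sets are open.

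They are also dense. For $g\in\mathcal M$ the difference $g-g_0$ vanishes to infinite order along $\rho=a$. Cutting it off in thinner and thinner collars, we approximate $g$ in $C^\infty$ by metrics that are round on some larger tube $T_b$. By Sections 4.2 and 4.3, each such metric is a limit, as $k\to\infty$, of metrics in $\mathcal U_l^{(1)}$, and also of metrics in $\mathcal U_l^{(2)}$.

By Baire's theorem the intersection of all these sets is dense in $\mathcal M$. A metric in the intersection has two sequences of eigenfunctions with $\lambda\to\infty$, which satisfy respectively
\begin{equation}
\|\Psi\|_p\ge c\,\lambda^{\frac{n-1}{2}-\frac np},\qquad
\|\Psi\|_p\ge c\,\lambda^{\frac{n-1}{2}(\frac12-\frac1p)}
\end{equation}
for all $2\le p\le\infty$. This proves B in a stronger form: \emph{a residual set of metrics in $\mathcal M$ attains all the bounds (\ref{Lp}), and the maximal growth takes place at the point $o$.}

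\section{Examples}

\subsection{$n=3$}

With $y_1+iy_2=\sin\rho\,e^{i\vartheta}$, the metric (\ref{metric}) becomes
\begin{equation}
g_\ep=d\rho^2+\sin^2\!\rho\,d\vartheta^2+\cos^2\!\rho\,(d\varphi+\ep\sin^2\!\rho\,d\vartheta)^2 ,
\end{equation}
and
\begin{equation}
2H=p_\rho^2+\frac{p_\varphi^2}{\cos^2\rho}+\frac{p_\vartheta^2}{\sin^2\rho}-2\ep p_\varphi p_\vartheta+\ep^2p_\varphi^2\sin^2\!\rho .
\end{equation}
The first three terms have the form of the angular integral of \cite{TTW}. The last two vanish for $p_\varphi=0$, but they change the motion of $\varphi$.

All geodesics from a point of the circle $z=0$ return at time $2\pi$, rotated through $-2\pi\ep p_\vartheta$. Apart from the circle itself, such a geodesic is closed exactly when $\ep p_\vartheta$ is rational. The eigenfunctions (\ref{zonal}) are
\begin{equation}
\Psi=\frac{1}{\pi\sqrt2}\,\frac{\sin(k+1)r}{\sin r},\qquad \cos r=\sin\rho\cos\vartheta,\qquad \lambda^2=k(k+2).
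\end{equation}
One may take $\ep=1/L$ for any positive integer $L$.

\subsection{$n=2$}

Consider a torus of revolution $d\rho^2+f(\rho)^2d\varphi^2$ with $f=\cos\rho$ for $|\rho|\le a$. By Section 4.4, arbitrarily small smooth perturbations outside this band produce maximal growth. The same holds for a surface of any genus containing the band.

When the fundamental group is infinite, these metrics have no self-focal point \cite[Theorem 7.37]{Besse}. They do not even have a point to which all geodesics return within a bounded time \cite{Bau}. By \cite{SZ02}, no analytic metric on such a surface has maximal growth.

\section{Conclusion}

Together with \cite{SZ16b}, the results above determine when maximal growth forces a pole. It does so for real analytic metrics in dimension two. It does not for analytic metrics in any higher dimension, nor for smooth metrics in any dimension $n\geq2$. In the smooth case it forces neither a self-focal point nor any condition on the topology.

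One related question is not settled here. The metrics of Section 4 contain an open family of closed geodesics, and those of Section 2 require $n\ge3$. We do not know whether a smooth \emph{surface} with maximal growth must have a point at which the closed directions have positive measure.

\end{document}
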